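\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
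\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\title{Linear forms in logarithms of algebraic numbers close to $1$:\\
removing the rank from the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $a_1,\dots,a_n$ be multiplicatively independent positive real algebraic numbers.
G.~V.~and D.~V.~Chudnovsky bounded integer linear forms in their logarithms from below with
the exponent $n-1+\rho(a)+\varepsilon$, where $\rho(a)\ge1$ is the rank of the conjugate
tuples. We prove the expected bound
\[
 |h_1\log a_1+\dots+h_n\log a_n|\ \ge\ C\max_i|h_i|^{-(n-1)-\varepsilon},
\]
and its multiplicative refinement, for numbers of bounded degree whose distance from $1$ is
at most a fixed, arbitrarily small, negative power of their height. The heights must be large
in terms of $\varepsilon$ and the other parameters, but they need not be comparable, and
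nothing is assumed about the conjugates. One may take $C=1$ outside a number of ranges of
$\max_i|h_i|$ that does not depend on the heights. The same method gives the optimal exponent,
up to $\varepsilon$, for polynomials of bounded degree in these logarithms. For instance, the
irrationality exponent of $\log(1+1/x)/\log(1+1/y)$ tends to $2$ as the integers $x\ne y$ tend
to infinity. For an arbitrary fixed tuple, such as $(2,3)$, the expected bound remains open.
\end{abstract}

\section{Introduction}

\subsection{Linear forms in \texorpdfstring{$n$}{n} logarithms}

We write $H(h)$ for the maximum norm of a non-zero integer vector $h$, and $\hgt$ for the
absolute logarithmic Weil height. Let $a_1,\dots,a_n$ be multiplicatively independent positive
real algebraic numbers, and let $\rho(a)\ge1$ be the rank of the group that the Galois
conjugates of the tuple $a$ generate. By \cite[Theorem~1.1]{CC}, for each $\varepsilon>0$
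there is $C>0$ with
\begin{equation}\label{eq:CC}
 |h_1\log a_1+\dots+h_n\log a_n|\ \ge\ C\,H(h)^{-(n-1+\rho(a))-\varepsilon}
 \qquad(h\in\Z^n\setminus\{0\}).
\end{equation}
In line with the conjecture of Lang and Waldschmidt \cite[Introduction to Chapters X and
XI]{La}, one expects that $\rho(a)$ can be deleted, and more precisely that
\begin{equation}\label{eq:main}
 |h_1\log a_1+\dots+h_n\log a_n|\ \ge\
 \frac{C\,H(h)^{1-\varepsilon}}{\prod_i\max(1,|h_i|)}\ \ge\ C\,H(h)^{-(n-1)-\varepsilon}.
\end{equation}
The box principle shows that $n-1$ cannot be lowered.

For $d\ge1$ and $\eta,c>0$ let $\cA(d,\eta,c)$ be the set of positive real algebraic numbers
$a$ of degree at most $d$ with
\[
 |\log a|\le e^{-\eta\hgt(a)}\qquad\text{and}\qquad\hgt(a)\ge c .
\]
For a reduced fraction $p/q$ the first condition is essentially $|p-q|\le q^{1-\eta}$. The
second removes only finitely many numbers.

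\begin{theorem}\label{thm:main}
Let $n\ge2$, $d\ge1$ and $\eta,\varepsilon>0$. There is $c=c(n,d,\eta,\varepsilon)$ such that
the following holds for all multiplicatively independent $a_1,\dots,a_n\in\cA(d,\eta,c)$.
\begin{enumerate}
\item There is $C>0$ such that \eqref{eq:main} holds for all $h\in\Z^n\setminus\{0\}$.
\item There are at most $c$ intervals of the form $[w,cw]$ such that \eqref{eq:main} holds
with $C=1$ whenever $\log H(h)$ exceeds $c\max_i\hgt(a_i)$ and lies in none of them.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} and the following statements are special cases of Theorem~\ref{thm:B}.

\begin{corollary}\label{cor:main}
Let $n,d\ge1$ and $\eta,\varepsilon>0$, let $c$ be large in terms of these, and let
$a_1,\dots,a_n\in\cA(d,\eta,c)$ be multiplicatively independent.
\begin{enumerate}
\item The bound \eqref{eq:main}, with $r$ in place of $n$, holds for any $r\ge2$
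multiplicatively independent products of rational powers of the $a_i$.
\item There is $C>0$ with $|h_0+h_1\log a_1+\dots+h_n\log a_n|\ge C\,H(h)^{-n-\varepsilon}$
for all $h\in\Z^{n+1}\setminus\{0\}$.
\item Put $r=\binom{n+d}n$. There is $C>0$ with
$|R(\log a_1,\dots,\log a_n)|\ge C\,H^{-(r-1)-\varepsilon}$ for every non-zero integer
polynomial $R$ of degree at most $d$ whose coefficients are bounded by $H$.
\end{enumerate}
\end{corollary}

\begin{example}\label{ex:count}
Fix $n\ge2$ and $\varepsilon>0$. There are at most $A^{2n}$ tuples of positive rational numbers
with numerators and denominators at most $A$. At least $A^{2n-o(1)}$ of them satisfy
\eqref{eq:main}, whereas \eqref{eq:CC} gives the exponent $n+\varepsilon$.
\end{example}

\subsection{Two logarithms}

Let $\mu$ denote the irrationality exponent. The bounds of \cite{CC} and \cite{G} are
$\mu(\log a/\log b)\le\rho(a,b)+2$ and $\mu(\log a)\le r(a)+2$, where $r(a)$ is the rank of the
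ratios of the conjugates of $a$.

\begin{corollary}\label{cor:two}
Let $c$ be large in terms of $d,\eta,\varepsilon$, and let $a,b\in\cA(d,\eta,c)$ be
multiplicatively independent. Then $\mu(\log a/\log b)$ and $\mu(\log a)$ lie in
$[2,2+\varepsilon]$.
\end{corollary}

\begin{example}\label{ex:two}
For integers $x\ne y$ with $\min(x,y)\to\infty$,
\[
 \mu\Bigl(\frac{\log(1+1/x)}{\log(1+1/y)}\Bigr)\to2,\qquad
 \mu\Bigl(\frac{\log(1+\sqrt2/x)}{\log(1+1/y)}\Bigr)\to2 .
\]
The bounds of \cite{CC} for these numbers are $3$ and $4$.
\end{example}

The corollaries and examples are proved in Section~\ref{sec:cor}.

\subsection{Context and method}

\paragraph{Relation to earlier work.}
The inequality \eqref{eq:CC} extends the results of \cite{L,C} and, like \cite{G}, rests on the
interpolation determinant introduced in \cite{OAI}. For rational $a_i$,
Corollary~\ref{cor:main}(2) holds without any closeness assumption \cite{C}. For forms without
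a constant term, however, none of these papers gives an exponent below $n$.

Numbers very close to $1$ are a classical subject. For the values of fixed $G$-functions at
$p/q$, Pad\'e approximations give effective exponents near the optimal one when $|p|$ is at
most a very small power of $q$ \cite{Ch,Z}. For logarithms this corresponds to a one-parameter
family of tuples with $\eta$ near $1$. Here $\eta$ is arbitrary, and the $a_i$ are unrelated
algebraic numbers; the price is effectivity. The algebraic independence of the logarithms of
the primes, as a qualitative statement, is deduced in \cite{Li} from a recent development by
OpenAI. We do not use it, nor any theorem of \cite{OAI,L,C,G,CC}.

\paragraph{What is not proved.}
The statement one would like is \eqref{eq:main} for every tuple and every $\varepsilon$. We
fall short of it: $\varepsilon$ is chosen before the tuple, and our results say nothing new
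about $\log3/\log2$. See Remark~\ref{rem:where}.

\paragraph{The idea.}
We follow the method of Roth and Schmidt \cite{S}, with the point $a$ as an additional block
$Y$ of variables. The auxiliary polynomial should vanish to high order along linear forms
whose coefficients are the $\log a_j$. We impose the corresponding conditions with $\log Y$ in
place of $\log a$, to high order at $Y=1$. By the law of large numbers the conditions are so few
that this order can exceed the degree in $Y$ by any prescribed factor. This pays for a small
$\eta$, and for a separate set of conditions at each embedding. Hence neither the degree nor
the rank enters the exponent.

The height of the polynomial is negligible beside the heights of $a$ and of the solutions, so
Faltings' product theorem is available. Two difficulties remain. First, differentiation in $Y$
must respect the conditions. We therefore replace $\log Y$ by $\log Y-t$, with new variables
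$t$, and later eliminate $t$ by Wronskians. Second, the conjugates of $a$ may lie on a
subvariety of small height. We carry out the elimination on that subvariety.

The variables $t$ are a version of the graded Pad\'e approximations of \cite{Ch}. The truncated
logarithms come from \cite{OAI,L}, and the use of sequences of relatively small height from
\cite{V}.

\paragraph{Organization and conventions.}
Section~\ref{sec:inputs} lists the inputs. Section~\ref{sec:red} states the general theorem and
prepares a sequence of counterexamples. Section~\ref{sec:nonv} proves the non-vanishing
result, and Section~\ref{sec:aux} constructs the auxiliary polynomial.
Sections~\ref{sec:min} and~\ref{sec:end} complete the proof. The height of a polynomial is that
of its projective coefficient vector, and $\|P\|$ is the sum of the absolute values of its
coefficients. Products and logarithms of vectors are taken coordinatewise.

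\section{Inputs}\label{sec:inputs}

\begin{theorem}[Product theorem]\label{thm:product}
Let $n_1,\dots,n_s\ge1$ and $\epsilon>0$. There is $c$ with the following property. Let
$d_1,\dots,d_s$ be integers with $d_j\ge c\,d_{j+1}$ for $j\le s$, where $d_{s+1}=1$. Let
$F\ne0$ be a polynomial over $\overline\Q$ in $s$ blocks of $n_1,\dots,n_s$ variables, of degree
at most $d_j$ in the $j$-th block. Let $V$ be an irreducible variety over $\overline\Q$ on which
all derivatives $\partial^\alpha F$ with $\sum_j|\alpha_j|/d_j\le\epsilon$ vanish. Then for some
$j$ there is a non-zero polynomial $R$ in the $j$-th block that vanishes on $V$, with
\[
 \deg R\le c,\qquad d_j\hgt(R)\le c\,(\hgt(F)+d_1).
\]
\end{theorem}

This is \cite[Theorems~3.1 and~3.3]{F}, in the form with absolute heights of
\cite[Theorems~1, 2 and Corollary]{E}, applied with a dummy last block. There $V$ is placed in
a proper product subvariety whose factors have degrees and heights bounded as above. One gets
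$R$ by specializing the Chow form of a proper factor; see \cite[Section~4.3]{BGS} for the
comparison of heights.

\begin{lemma}[{Siegel's lemma, \cite[Theorem~2.9.19]{BG}}]\label{lem:siegel}
A system of $M$ homogeneous linear equations of height at most $\mathfrak k$, over a number
field of degree $D$ and in $N\ge2DM$ unknowns, has a solution $x\in\Z^N\setminus\{0\}$ with
$\log H(x)\le\mathfrak k+\log N$.
\end{lemma}

\begin{lemma}[Generalized Wronskians]\label{lem:wr}
Let $K$ be a field with commuting derivations, and let $\phi_0,\dots,\phi_q\in K^s$ be linearly
independent over its field of constants. Consider the rows
$(\Delta\phi_{0,l},\dots,\Delta\phi_{q,l})$, where $l\le s$ and $\Delta$ is a product of at most
$q$ of the derivations. These rows span $K^{q+1}$.
\end{lemma}

\begin{proof}
Let $R_j\ne0$ be the span of the rows with $\Delta$ of order at most $j$. If $R_j=R_{j+1}$, then
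$R_j$ and its annihilator are stable under the derivations. The reduced echelon basis of the
annihilator is then constant, so the annihilator is zero. Thus $\dim R_j$ increases strictly
until it equals $q+1$.
\end{proof}

We use Ax's theorem \cite[Theorem~3]{Ax}: if $z_1,\dots,z_g$ are holomorphic germs, linearly
independent over $\Q$ modulo constants, then $\C(z,e^z)$ has transcendence degree at least
$g+\operatorname{rank}(dz)$ over $\C$. We also use $\log\lcm(1,\dots,l)\le2l$, Minkowski's second
theorem, and the inequalities of Liouville and Gelfond \cite{BG}.

\section{Reduction}\label{sec:red}

\begin{theorem}\label{thm:B}
Let $n,d\ge1$, $\eta>0$ and $0<\varepsilon\le1$. There is $c$ with the following property. Let
$a_1,\dots,a_n\in\cA(d,\eta,c)$ be multiplicatively independent, and put
$L=(\log a_1,\dots,\log a_n)$. Let $\xi_1,\dots,\xi_r\in\Z[\tau_1,\dots,\tau_n]$, $r\ge2$, be
linearly independent and of degree at most $d$, and put
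$\mathfrak h=\max_{j,l}(\hgt(a_j),\log\|\xi_l\|)$. Then the numbers $\log H(h)$, for the solutions
$h\in\Z^r\setminus\{0\}$ of
\begin{equation}\label{eq:sol}
 \Bigl|\sum_lh_l\xi_l(L)\Bigr|\prod_l\max(1,|h_l|)<H(h)^{1-\varepsilon},
\end{equation}
lie in the union of $[0,c\mathfrak h]$ and at most $c$ intervals $[w,cw]$.
\end{theorem}

Suppose that the theorem is false. For each integer $\nu\ge2$ choose a counterexample with
$c=\nu$. A greedy choice gives $\nu$ solutions of \eqref{eq:sol} whose logarithmic heights satisfy
\begin{equation}\label{eq:greedy}
 w_1>\nu\mathfrak h,\qquad w_{i+1}>\nu w_i .
\end{equation}

\paragraph{Sequences.}
Until the end of Section~\ref{sec:end} every object depends on $\nu$, unless it is called
\emph{constant}. Fix a non-principal ultrafilter on the indices $\nu$. Every assertion is meant
for a set of $\nu$ in this ultrafilter, and $O$, $o$ and $\gg$ refer to it. Estimates for a family
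of objects are uniform over the family. Thus a bounded integer is constant, and for
$x\ge0$, $y>0$ either $x=o(y)$ or $x\gg y$.

Let $E\subset\C$ be the Galois closure of $\Q(a_1,\dots,a_n)$. Then $D=[E:\Q]$ and $r$ are
constant. We number the elements of $\Gal(E/\Q)$, so that each $\sigma$ is also a sequence.

\paragraph{Levels.}
Call $j$ and $j'$ equivalent if $\hgt(a_j)/\hgt(a_{j'})$ and its inverse are bounded. The
\emph{level} $\omega'_j$ of $a_j$ is $\eta$ times the least height in its class. So
\begin{equation}\label{eq:level}
 \omega_j'\to\infty,\qquad|\log a_j|\le e^{-\omega'_j},\qquad\hgt(a_j)=O(\omega'_j),
\end{equation}
and of two different levels one is $o$ of the other. The sequences of algebraic numbers, modulo
the ultrafilter, form a field. For a level $\omega$, those of height $o(\omega)$ form an
algebraically closed subfield $\cS_\omega$.

\begin{lemma}[The torus]\label{lem:torus}
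There are a constant $g$, numbers $b_1,\dots,b_g\in E^\times$ with assigned levels
$\omega_1,\dots,\omega_g$, and for each $\sigma\in\Gal(E/\Q)$ a constant integer $n\times g$ matrix
$M_\sigma$ and numbers $\beta_{\sigma,j}\in E^\times$, such that:
\begin{enumerate}
\item[(i)] $\hgt(b_k)=O(\omega_k)$, and the $b_k$ of level $\omega$ are multiplicatively
independent modulo $\cS_\omega^\times$;
\item[(ii)] $a_j=\beta_{\sigma,j}\prod_k\sigma(b_k)^{M_{\sigma,jk}}$, where
$\hgt(\beta_{\sigma,j})=o(\omega'_j)$, and $M_{\sigma,jk}=0$ unless $\omega_k=\omega'_j$;
\item[(iii)] $M_\sigma$ has rank $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a level $\omega$ consider the group generated by all $\sigma^{-1}(a_j)$ with
$\omega'_j=\omega$. Its image modulo $\cS_\omega^\times$ is finitely generated, and it is
torsion-free because $\cS_\omega$ is algebraically closed. Let the $b_k$ of level $\omega$ be
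elements of the group that lift a basis of the image. Expressing $\sigma^{-1}(a_j)$ in this basis
and applying $\sigma$ gives (ii).

If (iii) fails, there is a constant integer relation $x\ne0$ among the rows of one level
$\omega$. Then $\alpha=\prod_ja_j^{x_j}\in E$ has height $o(\omega)$, and
$|\alpha-1|=O(e^{-\omega})$ by \eqref{eq:level}. Liouville's inequality forces $\alpha=1$, which is
excluded.
\end{proof}

\begin{lemma}[The germ]\label{lem:germ}
There are a constant set $B\subset\{1,\dots,g\}$, containing an index of every level, and
polynomials $f_k$ $(k\notin B)$ of bounded degree, with the following properties.
\begin{enumerate}
\item[(i)] For each level $\omega$, no non-zero polynomial of bounded degree and height
$o(\omega)$ vanishes at $(b_l)_{l\in B,\ \omega_l=\omega}$.
\item[(ii)] The polynomial $f_k$ has coefficients in $\cS_{\omega_k}$ and involves only $Y_k$ and
the $Y_l$ with $l\in B$, $\omega_l=\omega_k$. Moreover $f_k(b)=0$ and
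$(\partial f_k/\partial Y_k)(b)\ne0$. So the equations $f_k=0$ define at $b$ a germ $\cM$ of a
complex manifold, with coordinates $Y_B=(Y_l)_{l\in B}$.
\item[(iii)] The functions $z_k=\log(Y_k/b_k)$, $k\le g$, on $\cM$ are algebraically independent
over the field $\C(Y)$ generated by the coordinate functions on $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each level $\omega$ let $K$ be the field generated over $\cS_\omega$ by the $b_k$ of level
$\omega$. Choose a transcendence basis among these $b_k$; it is non-empty by
Lemma~\ref{lem:torus}. For the other indices let $f_k$ be the minimal polynomial of $b_k$,
cleared of denominators. This gives (i) and (ii).

By Lemma~\ref{lem:torus}(i) the divisors of the $b_k$ on a normal projective model of
$K/\cS_\omega$ are linearly independent. They are the residues of the forms $db_k/b_k$, so these
forms are linearly independent over $\cS_\omega$. Lemma~\ref{lem:wr}, applied to the vectors
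$(b_k^{-1}\partial b_k/\partial b_l)_l$, gives a non-zero determinant of derivatives. Implicit
differentiation expresses it as a rational function of $b$ and of the coefficients of the $f_k$,
whose denominator is a product of factors $b_k$ and $(\partial f_k/\partial Y_k)(b)$. For each
$\nu$ the same expression is the value at $b$ of the corresponding determinant of derivatives of
the $z_k$ on $\cM$. Hence the $dz_k$ of one level are linearly independent over $\C$.

Since $\cM$ is a product over the levels, all the $dz_k$ are linearly independent. Now (iii)
follows from Ax's theorem, because the rank of $dz$ and the transcendence degree of $\C(Y)$ both
equal $|B|$.
\end{proof}

\section{Non-vanishing}\label{sec:nonv}

\begin{definition}\label{def:frame}
A \emph{frame} consists of constants $m\ge1$ and $\kappa\ge4$ and the following data.
\begin{enumerate}
\item[(F1)] Numbers $w_1,\dots,w_m$ with $\omega=o(w_1)$ for all levels $\omega$, and
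$w_i=o(w_{i+1})$.
\item[(F2)] For each $i$ a constant $N_i$, which is $0$ or at least $2$. If $N_i\ge2$, linearly
independent vectors $v_{i,1},\dots,v_{i,N_i}\in\Z^{N_i}$, such that the hyperplane $W_i$ spanned by
the first $N_i-1$ of them has an equation of height $\gg w_i$.
\end{enumerate}
\end{definition}

Fix a frame. The letter $T$ always denotes a number with $w_m=o(T)$.

\paragraph{Polynomials and orders.}
We use variables $Y_k$ of weight $\omega_k$, and blocks $t_i=(t_{i,k})_{k\le g}$ and
$X_i=(X_{i,l})_{l\le N_i}$ of weight $w_i$. Let $Z$ be a list of indeterminates for the
coefficients of the $f_k$, of weight $\omega_k$. When a polynomial is regarded as a function, $Z$
takes its actual value. A polynomial $P\in\Z[Z,Y,t,X]$ is \emph{$T$-bounded} if its weighted
degree is $O(T)$ and $\|P\|\le e^{o(T)}$. Its ordinary degree is then $o(T)$.

The \emph{chart} is the substitution
\begin{equation}\label{eq:chart}
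 Y=b(1+y),\qquad t_i=u_i+\log(1+y),\qquad X_i=\sum_lx_{i,l}v_{i,l}.
\end{equation}
Give $y_k$ the weight $\omega_k$, give $u_{i,k}$ and $x_{i,N_i}$ the weight $w_i$, and give the other
$x_{i,l}$ the weight $0$. The order of a series is the least weight of its monomials, and $\ord P$
is the order of $P$ in the chart. Restricting $Y$ to $\cM$ gives $P^\cM\in\cO[u,x]$, where $\cO$ is
the ring of convergent series in $y_B$. By Lemma~\ref{lem:germ}(ii), $\ord P^\cM\ge\ord P$.

\paragraph{Truncation.}
For a variable $y$ of level $\omega$ put
$G_i(y)=\sum_{1\le l\le\kappa w_i/\omega}(-1)^{l+1}y^l/l$. Then:
\begin{enumerate}
\item[(G1)] $\log(1+y)-G_i(y)$ has order greater than $w_i$, and modulus at most
$2e^{-\kappa w_i/2}$ for $|y|\le e^{-\omega/2}$.
\item[(G2)] The products that contain $O(T/w_i)$ factors $G_i$ for each $i$ have a common
denominator $e^{o(T)}$. The moduli of the terms of $G_i(\frac12)$ have sum less than $1$.
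\end{enumerate}
Indeed, the logarithm of the denominator in (G2) is $O(T/\omega)$, with $\omega$ the least level.
By (G1), $\ord P$ does not change if $\log(1+y)$ is replaced by $G_i(y)$ in \eqref{eq:chart}.

\begin{lemma}[Derivatives]\label{lem:der}
Let $P$ be $T$-bounded. For the monomials $y_B^\lambda u^\gamma$ of weight at most $T$ there are
$T$-bounded polynomials $P_{\lambda,\gamma}$, involving only those $t_{i,k}$ that occur in $P$, with
the following property. For each $\mu\le T$, the $P_{\lambda,\gamma}^\cM$ with indices of weight at
most $\mu$ generate the same $\cO$-module as the derivatives
$\partial_{y_B}^\lambda\partial_u^\gamma P^\cM$ with indices of weight at most $\mu$.
\end{lemma}

\begin{proof}
For $k\notin B$ put $J_k=Y_k\,\partial f_k/\partial Y_k\in\Z[Z,Y]$. At each level let $J$ be the product
of the $J_k$ of that level; it is a unit on $\cM$. Put $\psi_l=J^2y'_l$ for $l\in B$ and
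$\psi_k=Jy'_k$ for $k\notin B$. After division by $JJ_k$, the equation $f_k(Y(1+\psi))=f_k(Y)$
becomes $y'_k=\Phi_k$. Here $\Phi_k\in\Z[Z,Y,y'_B,y'_k]$ does not depend on $\nu$, and each of its
terms is divisible by $(y'_k)^2$ or by some $y'_l$, $l\in B$.

Solve for $y'_k$ as a power series in $y'_B$ without constant term. The coefficient of
$(y'_B)^\lambda$ is an integer polynomial in the variables $Z,Y$ of the same level. By induction
its degree is at most $(2|\lambda|-1)\deg\Phi_k$. Its norm is $e^{O(|\lambda|)}$, by the implicit
function theorem applied to the majorant equation. So the majorants of all $\psi_k$ are at most
$\frac12$ when the $y'_l$ equal a small positive constant.

Let $P_{\lambda,\gamma}$ be the coefficient of $(y'_B)^\lambda(u')^\gamma$ in
\begin{equation}\label{eq:shift}
 P\bigl(Z,\ Y(1+\psi),\ (t_i+G_i(\psi)+u'_i)_i,\ X\bigr),
\end{equation}
multiplied by a common denominator. It is $T$-bounded by the bounds above and (G2).

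If $G_i(\psi)$ is replaced by $\log(1+\psi)$, then on $\cM$ the series \eqref{eq:shift} is the Taylor
expansion of $P^\cM$. Its coefficients are the derivatives of $P^\cM$, up to units of $\cO$. The
two series differ by the substitution $u'_i\mapsto u'_i+G_i(\psi)-\log(1+\psi)$, which has
coefficients in $\cO$. By (G1) neither this substitution nor its inverse lowers weights.
\end{proof}

\begin{proposition}\label{prop:nonv}
If $P$ is $T$-bounded and $P^\cM\ne0$, then $\ord P^\cM=o(T)$.
\end{proposition}

\begin{proof}
Call $(P,T)$ a \emph{bad pair} if $P$ is $T$-bounded, $P^\cM\ne0$ and $\ord P^\cM\gg T$. Starting from
a bad pair we remove variables one at a time, in a constant number of steps.

\emph{Removing $t$.} Let $t_{i,k}$ occur in $P$, with $i$ maximal. Write
\[
 P^\cM=\sum_{j=0}^qp_j\,t_{i,k}^j=\sum_{j=0}^q\phi_j\,u_{i,k}^j,\qquad p_q\ne0,\qquad q=O(T/w_i),
\]
where the $p_j$ are polynomials over $\C(Y)$ in $X$ and the other variables $t$. Since
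$t_{i,k}=u_{i,k}+z_k$, we have $\phi_j=\sum_l\binom ljp_lz_k^{l-j}$.

Give $x$ and the $u_{i,k'}$, $k'\ne k$, complex values for which $p_q$ remains non-zero. The $p_l$
become polynomials over $\C(Y)$ in $t_1,\dots,t_{i-1}$ and the $z_{k'}$, $k'\ne k$. By
Lemma~\ref{lem:germ}(iii), $z_k$ is transcendental over the field that these generate. The
$\phi_j$ have the distinct degrees $q-j$ in $z_k$, so they are linearly independent over $\C$ as
functions of $y_B,u_1,\dots,u_{i-1}$. Lemma~\ref{lem:wr} gives derivatives
$\Delta_0,\dots,\Delta_q$ in these variables, of order at most $q$, with
$\det(\Delta_l\phi_j)\ne0$. This determinant is also non-zero before the specialization. By (F1)
each $\Delta_l$ has weight at most $q\cdot o(w_i)=o(T)$.

By Lemma~\ref{lem:der} and multilinearity we can choose $P_0,\dots,P_q$ among the
$P_{\lambda,\gamma}$, with indices of weight $o(T)$, such that
\[
 \det\bigl([u_{i,k}^j]P_l^\cM\bigr)_{0\le l,j\le q}\ne0 .
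\]
The same lemma shows that $P_l^\cM$ has degree at most $q$ in $u_{i,k}$ and order at least
$2\theta T$, for a constant $\theta>0$. Put
\[
 P'=\det\bigl([t_{i,k}^j]P_l\bigr)_{0\le l,j\le q},\qquad T'=(q+1)T .
\]
Then $P'$ is $T'$-bounded and does not involve $t_{i,k}$. The passage from powers of $t_{i,k}$ to
powers of $u_{i,k}$ is unitriangular, so $(P')^\cM$ is the non-zero determinant above. In it, each
column with $jw_i\le\theta T$ has entries of order at least $\theta T$. Since $q=O(T/w_i)$, there
are $\gg q+1$ such columns. Hence $(P',T')$ is a bad pair.

\emph{Removing $Y_k$, $k\notin B$.} Now let $P$ be free of $t$ and involve $Y_k$. Write the
resultant of $f_k$ and $S-P$ with respect to $Y_k$ as $\sum_jR_jS^j$. The Sylvester matrix has
$O(T/\omega_k)$ rows from $f_k$ and boundedly many from $S-P$, so the $R_j$ are $T$-bounded. Up to
sign the leading one is a power of the leading coefficient of $f_k$, which is not zero on $\cM$.
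On $\cM$ we have $\sum_jR_jP^j=0$. So the first $R_j$ with $R_j^\cM\ne0$ is divisible there by
$P^\cM$, and $(R_j,T)$ is a bad pair.

\emph{The product theorem.} We are left with $P\in\Z[Z,Y_B,X]$. Substituting for $Z$ gives a
non-zero polynomial $F(Y_B,X)$. Its height is $o(T)$, because a variable $Z$ of weight $\omega$ has
degree $O(T/\omega)$ and a value of height $o(\omega)$. Group the variables into blocks by weight.
To a block of weight $w$ assign the degree $\lceil c_1T/w\rceil$, with a large constant $c_1$. These
degrees are $o(T)$; they tend to infinity, and so do their successive ratios.

Since $\ord F\gg T$, Theorem~\ref{thm:product} applies to $\{b_B\}\times\prod_iW_i$ with a constant
$\epsilon$. It gives a non-zero polynomial $R$ in one block, of weight $w$ say, that has bounded
degree and height $o(w)$ and vanishes on this variety. For a block of $Y_B$ this contradicts
Lemma~\ref{lem:germ}(i). For the block $X_i$, the equation of $W_i$ divides $R$, so it has height
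$o(w_i)$ by Gelfond's inequality. This contradicts (F2).
\end{proof}

\begin{corollary}\label{cor:nonv}
If $P\in\Z[Y,t,X]$ is non-zero and $T$-bounded, then
$\ord P\le\sum_k\omega_k\deg_{Y_k}P+o(T)$.
\end{corollary}

\begin{proof}
Expand $P$ in powers of $Y-b$, and take a non-zero term $(Y-b)^\lambda p(t,X)$ with $|\lambda|$
minimal. Let $P_1$ be the coefficient of $(y')^\lambda$ in $P\bigl(Y(1+y'),(t_i+G_i(y'))_i,X\bigr)$. By
(G2) a non-zero multiple of $P_1$ is $T$-bounded. Moreover $P_1(b,t,X)=b^\lambda p(t,X)$, so
$P_1^\cM\ne0$.

In the chart, the shifted polynomial arises from the series of $P$ by the substitutions
$y\mapsto y+y'+yy'$ and $u_i\mapsto u_i+G_i(y')-\log(1+y')$. These do not lower weights. Hence
$\ord P-\sum_k\omega_k\lambda_k\le\ord P_1\le\ord P_1^\cM=o(T)$.
\end{proof}

\section{The auxiliary polynomial}\label{sec:aux}

For a frame let $\cP$ be the polydisc
\[
 |y_k|\le e^{-\omega_k},\qquad|u_{i,k}|\le e^{-\kappa w_i},\qquad
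 |x_{i,N_i}|\le e^{-\kappa w_i},\qquad|x_{i,l}|\le1\quad(l<N_i).
\]
For $\sigma\in\Gal(E/\Q)$ we regard the following as functions on $\cP$:
\begin{equation}\label{eq:funcs}
\begin{gathered}
 Y=\sigma(b)(1+y),\qquad t_i=u_i+G_i(y),\qquad X_i=\sum_lx_{i,l}v_{i,l},\\
 s_j=\beta_{\sigma,j}\prod_kY_k^{M_{\sigma,jk}}-1,\qquad\tau^{(i)}=G_i(s)-M_\sigma t_i ,
\end{gathered}
\end{equation}
where $s_j$ has the level $\omega'_j$. By Lemma~\ref{lem:torus}(ii),
$\log(1+s)=L+M_\sigma\log(1+y)$. With \eqref{eq:level} and (G1) this gives, on $\cP$,
\begin{equation}\label{eq:tau}
 |s_j|\le\tfrac14e^{-\omega'_j/2},\qquad t_i=o(1),\qquad\tau^{(i)}=L+O(e^{-\kappa w_i/2}).
\end{equation}
Thus the same point $L$ appears at every embedding.

\begin{proposition}\label{prop:aux}
For all constants $0<\delta\le1$ and $\kappa\ge4$ there is a constant $p>0$, independent of $m$,
with the following property. Let a frame with this $\kappa$ be given, and let $\cV$ be a non-empty
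set of monomials in $t,X$ of weighted degree $O(T)$. Then it is impossible that for every $\sigma$
there are $e^{o(T)}$ functions $\phi_\gamma$ on $\cP$ and polynomials $q_{V,\gamma}\in\Q[s]$ such that:
\begin{enumerate}
\item[(a)] $V=\sum_\gamma q_{V,\gamma}(s)\phi_\gamma$ on $\cP$ for all $V\in\cV$;
\item[(b)] the $q_{V,\gamma}$ have a common denominator $e^{o(T)}$, and modulus at most $e^{o(T)}$
where all $|s_j|\le\frac12$;
\item[(c)] $|\phi_\gamma|\le e^{\kappa T/4+o(T)}$ for all $\gamma$, and
$|\phi_\gamma|\le e^{-\delta T+o(T)}$ except for at most $p|\cV|$ \emph{heavy} indices $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a constant $0<\theta<1$ with
\begin{equation}\label{eq:theta}
 \theta\Bigl(\kappa g+(D+1)\sum_k\frac{\hgt(b_k)}{\omega_k}\Bigr)\le\frac\delta2 .
\end{equation}
Put $K_k=\lfloor\theta T/\omega_k\rfloor$, $K'_j=\lfloor\theta T/\omega'_j\rfloor$ and
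$\cK=\prod_k\{0,\dots,K_k\}$. We look for
$P=\sum_{\alpha\in\cK}\sum_{V\in\cV}c_{\alpha,V}Y^\alpha V$ with integer coefficients.

\emph{The equations.} Fix $\sigma$. In each class of $\cK$ modulo the lattice spanned by the rows of
$M_\sigma$ choose a representative $\bar\alpha\in\cK$, and write $\alpha=\bar\alpha+\alpha'M_\sigma$. By
Lemma~\ref{lem:torus}(ii) and (iii), $\alpha'_j=O(K'_j)$. The points $\bar\alpha+\alpha''M_\sigma$ with
$0\le\alpha''_j\le K'_j$ are distinct, and their $k$-th coordinates are $O(K_k)$. So there are
$O(|\cK|/\prod_jK'_j)$ classes. On $\cP$,
\begin{equation}\label{eq:exp}
 P=\sum_{\bar\alpha,\gamma}Y^{\bar\alpha}Q_{\bar\alpha,\gamma}(s)\phi_\gamma,\qquad
 Q_{\bar\alpha,\gamma}(s)=\sum_{\alpha\equiv\bar\alpha}\sum_V
 c_{\alpha,V}\,\beta_\sigma^{-\alpha'}(1+s)^{\alpha'}q_{V,\gamma}(s).
\end{equation}
For all $\sigma$, all $\bar\alpha$ and all heavy $\gamma$ we require
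\[
 [s^\lambda]Q_{\bar\alpha,\gamma}=0\qquad\text{whenever}\qquad\sum_j\omega'_j\lambda_j<\kappa T .
\]
There are $O(\prod_jK'_j)$ such $\lambda$. So the number of equations is $O(p|\cK||\cV|)$, with an
implied constant that depends only on $\theta$, $\kappa$ and the matrices $M_\sigma$. Choose $p$ so
that this number is at most $|\cK||\cV|/(2D)$.

The equations are defined over $E$ and have height $o(T)$. This follows from (b) and Cauchy's
estimate on $|s_j|=\frac12$, because $|\lambda|$, $|\alpha'_j|$ and $K'_j\hgt(\beta_{\sigma,j})$ are
$o(T)$. Lemma~\ref{lem:siegel} gives a non-zero $T$-bounded solution $P$.

\emph{Analytic upper bound.} Every $Q_{\bar\alpha,\gamma}$ has modulus at most $e^{o(T)}$ where all
$|s_j|\le\frac12$. So its coefficient of $s^\lambda$ is at most $2^{|\lambda|}e^{o(T)}$. For heavy
$\gamma$, the equations and \eqref{eq:tau} give $|Q_{\bar\alpha,\gamma}|\le e^{-\kappa T/2+o(T)}$ on
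$\cP$. By (c) and $\kappa\ge4$, all products $Q_{\bar\alpha,\gamma}\phi_\gamma$ are therefore at most
$e^{-\delta T+o(T)}$. Since $\log|\sigma b_k|\le D\hgt(b_k)$, \eqref{eq:exp} gives, for every $\sigma$,
\begin{equation}\label{eq:upper}
 \log\sup_\cP|P|\le-\delta T+D\sum_kK_k\hgt(b_k)+o(T).
\end{equation}

\emph{Arithmetic lower bound.} For $\sigma=1$ the substitution \eqref{eq:funcs} turns $P$ into a
non-zero polynomial in $y,u,x$ of order $\mu=\ord P$. Let $\zeta\ne0$ be the coefficient of a
monomial of weight $\mu$. For general $\sigma$ the corresponding coefficient is $\sigma(\zeta)$. By
(G2), $\zeta$ is an integer polynomial in $b$, of degree at most $K_k$ in $b_k$, divided by an integer
$e^{o(T)}$. The product formula gives
\[
 \max_\sigma\log|\sigma\zeta|\ge-\sum_kK_k\hgt(b_k)-o(T).
\]

\emph{Comparison.} By Cauchy's estimate, $\log|\sigma\zeta|$ is at most $\kappa\mu$ plus the right
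side of \eqref{eq:upper}. Corollary~\ref{cor:nonv} gives $\mu\le g\theta T+o(T)$. Together with
\eqref{eq:theta} these bounds yield $\delta T\le\delta T/2+o(T)$, a contradiction.
\end{proof}

Our first application replaces Liouville's inequality in Schmidt's argument.

\begin{lemma}\label{lem:liou}
Suppose that $\omega=o(w)$ for all levels $\omega$. If $R\in\Z[\tau_1,\dots,\tau_n]$ is non-zero, of
degree at most $d$, and $\log\|R\|=o(w)$, then $|R(L)|\ge e^{-o(w)}$. In particular $R(L)\ne0$ for
every non-zero integer polynomial $R$ of degree at most $d$.
\end{lemma}

\begin{proof}
Otherwise, after multiplying $w$ by a constant, $|R(L)|\le e^{-w}$. Then $q=\deg R\ge1$. Take the
frame with $m=1$, $\kappa=4$, $w_1=w$ and $N_1=0$. Put $\delta=1$, $T=w^2$ and $l=\lceil w\rceil$.
There is one block $t$, and in this proof $t_1,\dots,t_g$ denote its coordinates. Let $\cV$ consist
of the monomials in $t$ of degree at most $Kl$, where $K$ is a large constant integer.

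Fix $\sigma$ and put $v=R(G-M_\sigma t)$, where $G$ is a vector of indeterminates standing for
$G_1(s)$. The part of $v$ of degree $q$ in $t$ does not involve $G$. It is non-zero because
$M_\sigma$ has rank $n$. After a constant unimodular change of the coordinates $t$, the coefficient
$R_0$ of $t_1^q$ is therefore a non-zero integer.

In a monomial $V\in\cV$ replace $t_1^q$ repeatedly by $R_0^{-1}(v-\text{the other terms of }v)$,
treating $v$ as a new variable of degree $q$. Each replacement lowers the degree in $t_1$ and does
not raise the total degree. After at most $Kl$ rounds, $V$ is a linear combination of the functions
\[
 \phi=v^jt^\mu,\qquad\mu_1<q,\quad qj+|\mu|\le Kl .
\]
The coefficients lie in $R_0^{-Kl}\Z[G]$, and have degree at most $Kl$ and norm at most
$e^{o(T)}$. This gives (a) and (b).

By \eqref{eq:tau}, $|v|\le2e^{-w}$ on $\cP$. So $|\phi|\le1$, and $|\phi|\le e^{-T+o(T)}$ if $j\ge l$.
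The $\phi$ with $j<l$ are as many as the monomials of degree at most $Kl$ whose degree in $t_1$ is
less than $ql$. Their number is at most $(gq/K)|\cV|$. For $K>gq/p$ this contradicts
Proposition~\ref{prop:aux}. The last assertion follows by taking $w$ large.
\end{proof}

\section{Successive minima}\label{sec:min}

This section adapts Schmidt's passage to exterior powers \cite{S}. We begin with Evertse's
form of Davenport's lemma; compare \cite[Section~7.5]{BG}.

\begin{lemma}\label{lem:ev}
Let $e_1,\dots,e_r$ be a basis of a real vector space, and let $\ell_1,\dots,\ell_r$ be independent
linear forms with $|\ell_i(e_j)|\le\lambda_j$, where $\lambda_1\le\dots\le\lambda_r$. After renumbering
the forms, there are $e'_j\in e_j+\sum_{l<j}\Z e_l$ with
$|\ell_i(e'_j)|\le c(r)\min(\lambda_i,\lambda_j)$.
\end{lemma}

\begin{proof}
We use induction on $r$. On the span $V'$ of $e_1,\dots,e_{r-1}$ the forms satisfy a linear
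relation. Renumber them so that there $\ell_r=\sum_{i<r}\alpha_i\ell_i$ with $|\alpha_i|\le1$. Apply the
lemma to $V'$ and $\ell_1,\dots,\ell_{r-1}$; then also $\ell_r(e'_j)=O(\lambda_j)$ for $j<r$.

Choose $u=\sum_{l<r}\theta_le'_l$ with $\ell_i(u)=\ell_i(e_r)$ for $i<r$. Then $\ell_r(u)=O(\lambda_r)$. The
vector $e'_r=e_r-\sum_l\lfloor\theta_l\rfloor e'_l=(e_r-u)+\sum_l\{\theta_l\}e'_l$ satisfies the required
bounds.
\end{proof}

\begin{proposition}\label{prop:min}
Let $h$ be a solution of \eqref{eq:sol}, and suppose that $w=\log H(h)$ satisfies $\mathfrak h=o(w)$.
Then there are a constant $N$ with $2\le N\le2^r$, and:
\begin{enumerate}
\item[(i)] an $N\times N$ matrix $A(\tau)$ over $\Z[\tau]$, with entries of degree at most $d$ and norm
at most $e^{o(w)}$, such that $|\det A(L)|=e^{o(w)}$;
\item[(ii)] real numbers $c_1,\dots,c_N$ with $|c_j|\le3r^2$ and $\sum_jc_j\le-\varepsilon/(2r^2)$;
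\item[(iii)] vectors $v_1,\dots,v_{N-1}\in\Z^N$ with $|(A(L)v_l)_j|\le e^{c_jw}$ for all $l$ and $j$,
spanning a hyperplane whose equation has height $\gg w$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $|h_1|=H(h)$. Consider the forms $\Lambda_1(x)=\sum_lx_l\xi_l(L)$ and
$\Lambda_j(x)=x_j$ for $2\le j\le r$. Their determinant $\xi_1(L)$ has modulus $e^{o(w)}$ by
Lemma~\ref{lem:liou}. Put
\[
 B_j=\max(1,|h_j|)\,e^{\varepsilon w/r}\quad(j\ge2),\qquad B_1=(B_2\cdots B_r)^{-1}.
\]
Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of $\Z^r$ for the norm
$\max_j|\Lambda_j(x)|/B_j$, attained at independent vectors $e_1,\dots,e_r$. We have $|\log B_j|\le rw$,
and hence $|\log\lambda_j|\le(r+o(1))w$. Minkowski's theorem gives $\prod_j\lambda_j=e^{o(w)}$, and
\eqref{eq:sol} gives $\lambda_1\le e^{-\varepsilon w/r}$. So there is $k<r$ with
$\lambda_k/\lambda_{k+1}\le e^{-\varepsilon w/r^2}$.

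\emph{The box.} Let $A(\tau)$ be the $(r-k)$-th exterior power of the matrix of the $\Lambda_j$, with
$\tau$ in place of $L$, and let $N=\binom rk$. Only one form depends on $\tau$, so (i) holds.

Apply Lemma~\ref{lem:ev} to the forms $\Lambda_j/B_j$, and let $\pi$ be the renumbering. Let $I$ and $J$
run over the subsets of $\{1,\dots,r\}$ of size $r-k$, and let $I_0=\{k+1,\dots,r\}$. Write
$\lambda_I=\prod_{i\in I}\lambda_i$, and similarly $B_I$. Put $v_J=\bigwedge_{j\in J}e'_j$. The coordinate of
$A(L)v_J$ with index $\pi(I)$ is $O(B_{\pi(I)}\min(\lambda_I,\lambda_J))$. For $J\ne I_0$ it is therefore at
most $c_2R_I$, with a constant $c_2$, where
\[
 R_I=B_{\pi(I)}\lambda_I\quad(I\ne I_0),\qquad R_{I_0}=B_{\pi(I_0)}\lambda_{I_0}\,\lambda_k/\lambda_{k+1}.
\]
We have $\prod_IR_I=e^{o(w)}\lambda_k/\lambda_{k+1}$ and $|\log R_I|\le(2r^2+o(1))w$. So the numbers
$w^{-1}\log(c_2R_I)$ satisfy (ii), and the vectors $v_J$, $J\ne I_0$, satisfy the inequalities in
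(iii).

\emph{The height.} These vectors span the hyperplane $\{x:x\wedge\mathbf p=0\}$, where $\mathbf p$ is the
primitive integer vector on the line through $e_1\wedge\dots\wedge e_k$. By Lemma~\ref{lem:liou},
$\Lambda_1(e_1)\ne0$. So there is a set $I'\ni1$ of size $k$ such that the forms $\Lambda_i$, $i\in I'$, are
independent on the span of $e_1,\dots,e_k$. Since $I'$ omits an index $j\ge2$, and since
$\lambda_1\cdots\lambda_k\le e^{o(w)}$,
\[
 0<\Bigl|\Bigl(\bigwedge_{i\in I'}\Lambda_i\Bigr)(\mathbf p)\Bigr|\le k!\,B_{I'}\lambda_1\cdots\lambda_k
 \le e^{-\varepsilon w/r+o(w)}.
\]
This number is a linear combination of the $\xi_l(L)$ whose non-zero coefficients are, up to sign,
coordinates of $\mathbf p$. Lemma~\ref{lem:liou} now excludes $\log H(\mathbf p)=o(w)$.
\end{proof}

\section{Parameters and the end of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $c_*=3r^2$, $\kappa=4c_*$ and $\delta=\varepsilon/(2^{r+3}r^2)$. Let $p$ be the constant of
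Proposition~\ref{prop:aux}, and choose a constant $m$ with
\begin{equation}\label{eq:m}
 \frac{c_*^2}{\delta^2m}\exp(2^rdg)\le p .
\end{equation}
Take the first $m$ solutions in \eqref{eq:greedy}. Proposition~\ref{prop:min} attaches to the $i$-th
of them data $N_i$, $A_i$, $c_{i,j}$ and $v_{i,l}$. Let $v_{i,N_i}$ be a standard basis vector outside
the hyperplane spanned by the other $v_{i,l}$. This is a frame. Put $T=w_m^2$ and
$d_i=\lfloor T/(mw_i)\rfloor$. Let $\cV$ be the set of monomials of degree exactly $d_i$ in each block
$X_i$ and of degree at most $md_i$ in each variable $t_{i,k}$.

\emph{Conditions (a) and (b).} Fix $\sigma$. By \eqref{eq:tau}, $|\det A_i(\tau^{(i)})|=e^{o(w_i)}$ on
$\cP$. Put
\[
 X'_i=\frac{A_i(\tau^{(i)})X_i}{\det A_i(\tau^{(i)})},\qquad\text{so that}\qquad
 X_i=A_i^*\bigl(G_i(s)-M_\sigma t_i\bigr)X'_i ,
\]
where $A_i^*$ is the adjugate matrix. Its entries have degree at most $2^rd$ and norm at most
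$e^{o(w_i)}$. Substituting, we write each $V\in\cV$ as a linear combination over $\Q[s]$ of the
functions
\[
 \phi=t^\mu(X')^\gamma,\qquad|\gamma_i|=d_i,\quad\mu_{i,k}\le(m+2^rd)d_i .
\]
There are $e^{o(T)}$ of them, and (b) follows from (G2).

\emph{Condition (c).} By Proposition~\ref{prop:min} the coordinates of the $v_{i,l}$ are at most
$e^{(c_*+o(1))w_i}$. Hence on $\cP$, by \eqref{eq:tau},
\[
 |X'_{i,j}|\le e^{o(w_i)}\bigl(e^{c_{i,j}w_i}+e^{-\kappa w_i}+e^{(c_*-\kappa/2)w_i}\bigr)
 \le e^{(c_{i,j}+o(1))w_i}.
\]
So $|\phi|\le e^{S(\gamma)+o(T)}$, where $S(\gamma)=\sum_{i,j}c_{i,j}w_i\gamma_{i,j}\le c_*T=\kappa T/4$.

Choose $\gamma$ uniformly at random. Then $S(\gamma)$ is a sum of $m$ independent variables, each
bounded by $c_*T/m$. By symmetry its mean is
\[
 \sum_i\frac{d_iw_i}{N_i}\sum_jc_{i,j}\le-(1-o(1))\frac{\varepsilon T}{2^{r+1}r^2}\le-2\delta T .
\]
By Chebyshev's inequality the proportion of $\gamma$ with $S(\gamma)>-\delta T$ is at most
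$c_*^2/(\delta^2m)$. The number of exponents $\mu$ exceeds the number of exponents of $t$ in $\cV$ by a
factor at most $(1+2^rd/m)^{gm}\le\exp(2^rdg)$. By \eqref{eq:m} at most $p|\cV|$ of the $\phi$ are
heavy.

This contradicts Proposition~\ref{prop:aux}, so the sequence of counterexamples does not exist.
\end{proof}

\section{The corollaries}\label{sec:cor}

We may assume that $\varepsilon\le1$. In the situation of Theorem~\ref{thm:B}, the inequality
\eqref{eq:sol} has finitely many solutions. The form $\sum_lh_l\xi_l(L)$ vanishes at no $h\ne0$,
since otherwise all multiples of $h$ would be solutions. Hence there is $C>0$ with
\begin{equation}\label{eq:all}
 \Bigl|\sum_lh_l\xi_l(L)\Bigr|\ge\frac{C\,H(h)^{1-\varepsilon}}{\prod_l\max(1,|h_l|)}
 \ge C\,H(h)^{-(r-1)-\varepsilon}\qquad(h\in\Z^r\setminus\{0\}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor:main} and~\ref{cor:two}]
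For Theorem~\ref{thm:main} take $\xi_l=\tau_l$ in Theorem~\ref{thm:B} and \eqref{eq:all}. For the three
parts of Corollary~\ref{cor:main} take, respectively, the linear forms given by the exponents
(multiplied by a common denominator), the polynomials $1,\tau_1,\dots,\tau_n$, and all monomials of
degree at most $d$. The upper bounds in Corollary~\ref{cor:two} are the cases $(\tau_1,\tau_2)$ and
$(1,\tau_1)$. The lower bounds hold for every irrational number.
\end{proof}

\begin{proof}[Proof of Example~\ref{ex:count}]
Fix $0<\eta<1$ and let $A$ be large. Take distinct primes $q_i\in(A/2,3A/4]$ and even integers $p_i$
with $0<p_i-q_i\le A^{1-\eta}/2$. No $q_i$ divides any $p_j$, so the fractions $p_i/q_i$ are
multiplicatively independent. They lie in $\cA(1,\eta,c)$, and there are
$\gg(A^{2-\eta}/\log A)^n$ such tuples. Finally $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Example~\ref{ex:two}]
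The numbers $1+1/x$ and $1+\sqrt2/x$ have height $\log x+O(1)$, so they lie in
$\cA(2,\frac12,c)$ for large $x$. The number $1+1/x$ is not a proper power in $\Q$. Hence $1+1/x$ and
$1+1/y$ are multiplicatively independent for $x\ne y$. No non-zero power of $1+\sqrt2/x$ is
rational, because its conjugate has a smaller modulus. So the second pair is multiplicatively
independent as well, and it has rank $2$. Now apply Corollary~\ref{cor:two}.
\end{proof}

\section{Remarks}

\begin{remark}[Where closeness to $1$ is used]\label{rem:where}
Vanishing to order about $T/\omega$ at $Y=1$ gains a factor about $e^{-T}$ at $a$, while it adds
only $O(T/\omega)$ to the height of $P$. Proposition~\ref{prop:nonv} needs this height to be a small
fraction of $T$, and the admissible fraction decreases quickly with $m$. So $\omega$ must be large
in terms of $m$, while $m$ grows with $\hgt(a)/\omega$ and with $1/\varepsilon$. This is why our argument
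does not reach a fixed tuple with arbitrarily small $\varepsilon$.
\end{remark}

\begin{remark}[Ineffectivity]
The proof bounds the number of exceptional intervals in Theorem~\ref{thm:main}(2), but not their
position, so it gives no value for $C$. Since we argue with a sequence of counterexamples, it
gives no value for $c$ either.
\end{remark}

\end{document}
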